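# Braid groups in Hecke algebras at roots of unity: arithmeticity and finite images

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a root of unity whose order is not $1,2,3,4$ or $6$. We prove that the braid group has arithmetic image in every irreducible representation of the Hecke algebra $H_n(q)$ other than the unitary Jones–Wenzl representations, and we identify the ambient group. We also determine images of braid and Artin groups over finite fields without assuming that the Hecke algebra is semisimple.

## 1. Introduction

Let $H_n$ be the quotient of the group algebra of the braid group $B_n$ by the relations $(\sigma_i-q)(\sigma_i+1)=0$, where $q$ has finite order $e>1$. It is semisimple only for $n<e$. Its simple modules $D^\lambda$ are the heads of the Specht modules $S^\lambda$ with $\lambda$ an $e$-regular partition. If $\lambda$ has $k$ rows, put
$$\chi(\lambda)=\lambda_1-\lambda_k+k .$$
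The $D^\lambda$ with $\chi(\lambda)\le e$ are the *Jones–Wenzl modules*. For each $n$ there are fewer than $2^{e-1}$ of them.

**Previous results.** The image of $B_n$ has been determined in the following cases.

- Marin [Ma] found its Zariski closure for generic $q$. Freedman, Larsen and Wang [FLW] found its closure in the Jones–Wenzl modules; see also Kuperberg [Ku].
- Over finite fields, Brunat, Magaard and Marin [BM, BMM] treated type $A$, and Esterle [E1, E2] treated other finite Coxeter types. All assume semisimplicity. The introduction of [BMM] poses the non-semisimple problem and calls it "a completely unexplored territory, also over the complex numbers".
- The Burau representation has arithmetic image for $e=2$ (A'Campo [AC]), for $n>2e$ (Venkataramana [V]), and for $n>e$ when $e\ge5$, $e\ne6$ (Menet and Nguyen [MN]).

To our knowledge, arithmeticity had not been proved for any family of infinite images beyond the Burau representation and its exterior powers.

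**Results.** Put $K=\mathbb Q(q)$ and $F=\mathbb Q(q+q^{-1})$. A simple module $D$ over $K$ determines a classical group $G_D$ (§2). If $D$ is not isomorphic to its Mullineux twist $D^\#$, then $G_D$ is the special unitary group of the invariant Hermitian form. Otherwise it is an $F$-form of a special orthogonal or symplectic group. We regard all groups as $\mathbb Q$-groups by restriction of scalars, and take Zariski closures over $\mathbb Q$. The *hooks* are the exterior powers of the simple Burau module, suitably normalised.

**Theorem A.** *Let $q\in\mathbb C$ have finite order $e\notin\{1,2,3,4,6\}$, and let $D$ be a simple $H_n$-module over $K$.*

1. *If $n\ge5$ and $D$ is not a hook, the image of $[B_n,B_n]$ is Zariski dense in $G_D$.*
2. *If $D$ is not a Jones–Wenzl module, the image of $B_n$ is an arithmetic subgroup of its Zariski closure. The same holds for any direct sum of such modules.*

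The groups attached to Jones–Wenzl modules are anisotropic. So the image has finite index in the ambient arithmetic group whenever that group is not cocompact. For example, part 2 applies to all Temperley–Lieb modules $D^{(a,b)}$ with $b\ge1$ and $a-b\ge e-1$. Some exception is necessary: for $n=3$ the projective image is a triangle group, and only finitely many triangle groups are arithmetic [T].

**Theorem B.** *Let $p$ be odd, let $q\in\overline{\mathbb F}_p$ have order $e\ge8$, $e\ne10$, and put $k=\mathbb F_p(q+q^{-1})$. Let $n\ge6$, and let $D$ be a simple $H_n$-module of dimension $d$ that is not a hook. The image of $[B_n,B_n]$ is*

- *$SL_d(k)$ if $D\not\cong D^\#$ and $q\in k$;*
- *$SU_d$ for the extension $k(q)/k$ if $D\not\cong D^\#$ and $q\notin k$;*
- *$Sp_d(k)$ or $\Omega^\pm_d(k)$ if $D\cong D^\#$.*

There is no upper bound on $n$. Theorem 8 is a joint version, which also covers types $B_n$, $D_n$, $E_7$, $E_8$ and affine type $A$.

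We do not decide arithmeticity for Jones–Wenzl modules, and we do not treat the excluded values of $e$ and $p$.

**Method.** We show that a subspace of $H_n$ normalised by $B_n$ is controlled by an associative ideal (§4). We apply this to the normal closure of a unipotent power of a full twist. Superrigidity then turns arithmeticity on $n-1$ strands into a supply of low-rank unipotent elements on $n$ strands, and these force arithmeticity.

The use of degenerate forms and horospherical subgroups follows [V]. The Lie algebra in §4 is an analogue of the one in [Ma]. The calculus used there comes from Herstein's Lie theory of rings and from the theory of root-graded Lie algebras.

## 2. Preliminaries

Until §8, $q$ is as in Theorem A. In particular $e\ge5$ and $F\ne\mathbb Q$.

### The involution

Put $s_i=\sigma_i/(q-1)$ and $p_i=(q-\sigma_i)/(q+1)$. The $p_i$ are idempotents, and
$$s_i^2-s_i+(2-q-q^{-1})^{-1}=0 .$$
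So the $s_i$ generate an $F$-form $A_n$ of $H_n$. There is a linear anti-involution $*$ with $s_i^*=1-s_i$. It satisfies $p_i^*=1-p_i$ and $\sigma_i^*=-q\sigma_i^{-1}$. Write $\tau(x)=x-x^*$.

Let $\Gamma_n$ be the image of $[B_n,B_n]$ in $H_n$. It lies in an order of $A_n$, and its elements satisfy $g^*g=1$. It has finite index in the image of $B_n$, since $\sigma_1^{2e}=1$.

Let $D^\#$ be the dual of $D$, made into a module through $*$. Both $\#$ and Galois conjugation over $A_n$ send the class of $S^\lambda$ to that of $S^{\lambda'}$. These classes span the Grothendieck group, so the two operations agree on simple modules. Hence $*$ descends to the image $E_D$ of $A_n$ in $\mathrm{End}_K(D)$, and
$$E_D\otimes_FK=\prod_{D'\in\{D,D^\#\}}\mathrm{End}_K(D'),$$
with a single factor if $D\cong D^\#$.

Write $E_D=\mathrm{End}_{\Delta_D}(\mathcal V_D)$, so that $*$ is the adjoint for a Hermitian or skew-Hermitian form on $\mathcal V_D$. If $D\not\cong D^\#$ then $\Delta_D=K$. Otherwise $\Delta_D$ is $F$ or a quaternion algebra. Define
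$$G_D=\{g\in E_D: g^*g=1,\ \det\nolimits_D g=1\}.$$
Its Lie algebra is $\tau([E_D,E_D])$.

The algebra $H_4$ is semisimple. Let $f\in A_4$ be the central idempotent of $S^{(2,2)}$, and let $I_n$ be the ideal it generates in $A_n$ or $H_n$. From now on a *hook* means a simple module killed by $f$; Lemma 1 reconciles this with §1. Composition factors of hook-shaped Specht modules are hooks. The partitions $(3,2)$ and $(2,2,1)$ are $e$-cores, so $I_5\subset H_5$ is a product of two $5\times5$ matrix algebras, exchanged by $*$.

### Representation theory

We use these standard facts [Mt, Br, GV, W, GW].

**(R1)** The elements $X_k=q^{1-k}\sigma_{k-1}\cdots\sigma_1^2\cdots\sigma_{k-1}$ commute and have eigenvalues $q^i$, $i\in\mathbb Z/e$. Their generalised eigenspaces define *weights* $(i_1,\dots,i_n)$. The weights of $S^\lambda$ are the residue sequences of standard tableaux. All weights of a simple module have the same *content* (multiset of entries), and $\#$ negates weights. Young's branching rule holds in the Grothendieck group. If $\lambda$ is an $e$-core, $S^\lambda$ is simple and projective.

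**(R2)** If $i_k=i_{k+1}$, then $X_k$ is not semisimple on the weight space. If $i_k-i_{k+1}\ne0,\pm1$, there is an isomorphism, commuting with $X_1,\dots,X_{k-1}$, onto the weight space with these two entries exchanged.

**(R3)** For $D$ simple, let $D[i]$ be the generalised $q^i$-eigenspace of $X_n$. It is an $H_{n-1}$-module. If it is nonzero, its socle is simple and isomorphic to its head, and $D$ is determined by $i$ and this socle. In particular the socle of $D|_{H_{n-1}}$ is multiplicity-free.

**(R4)** A removable node $A$ of $\lambda$ is *normal* if the addable nodes of the same residue above $A$ can be matched with distinct removable nodes of that residue lying between them and $A$. The lowest normal node of each residue is *good*. If $A$ is normal and $\lambda\setminus A$ is $e$-regular, then $D^{\lambda\setminus A}$ is a composition factor of $D^\lambda|_{H_{n-1}}$. Regularity is automatic if $A$ is good.

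**(R5)** Jones–Wenzl modules are unitary for $q=\exp(2\pi i/e)$.

A module induced from a one-dimensional $H_{n-1}$-module has only hooks as composition factors. Frobenius reciprocity therefore gives:

**(R6)** If the restriction of an $H_n$-module to $H_{n-1}$ has a one-dimensional submodule, then the module has a hook in its socle.

### Arithmetic groups

Let $G$ be a connected almost $\mathbb Q$-simple group of real rank at least $2$.

**(A1)** A Zariski-dense subgroup of $G(\mathbb Z)$ has finite index if it contains a finite-index subgroup of $U(\mathbb Z)$, where $U$ is the unipotent radical of a proper parabolic $\mathbb Q$-subgroup. This is due to Raghunathan and Venkataramana, and in this form to Benoist and Miquel [BeM].

**(A2)** Noncentral normal subgroups of an arithmetic subgroup of $G$ have finite index. Every linear representation over $\mathbb Q$ of such an arithmetic subgroup virtually extends to an algebraic representation of the simply connected cover of $G$ [Mg, Ch. VIII].

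We also use that surjective $\mathbb Q$-morphisms preserve arithmeticity, and that a Zariski-dense subgroup of $U(\mathbb Z)$ has finite index when $U$ is unipotent.

A nilpotent element $Y$ is *virtually in* a group $\Gamma$ if $\exp(NY)\in\Gamma$ for some integer $N\ge1$. If $\Gamma$ is arithmetic, this holds for every rational nilpotent element of the Lie algebra.

## 3. Hooks

This section is valid over any algebraically closed field of characteristic $\neq2$, for $e\ge5$.

In the $n$-dimensional Burau representation, $p_i=v_i\varphi_i$ has rank one. The vectors $v_i$ are independent, as are the covectors $\varphi_i$, and $\varphi_i(v_j)\ne0$ exactly when $|i-j|\le1$. The $v_i\varphi_j$ span an algebra $\mathcal B$ of dimension $(n-1)^2$.

Let $V_n$ be the span of the $v_i$ modulo the common kernel of the $\varphi_j$ in that span. Its dimension is $n-1$, or $n-2$ if $e\mid n$. The algebra $\mathcal B$ maps onto $\mathrm{End}(V_n)$. Letting the $p_i$ act as derivations makes $\Lambda^bV_n$ an $H_n$-module, which equals $S^{(n-b,1^b)}$ if $e\nmid n$.

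**Lemma 1.** *The span $\mathcal P$ of the $B_n$-conjugates of $p_1$ in $H_n/I_n$ is a Lie algebra, and it maps isomorphically onto $\mathcal B$. The hooks are exactly the modules $\Lambda^bV_n$.*

*Proof.* The operators $\mathrm{ad}\,p_i$ and $\mathrm{Ad}\,\sigma_i$ are semisimple with the same eigenspaces. So each is a polynomial in the other, and $\mathcal P$ is a Lie algebra.

Place the punctures on a line. An arc $\alpha$ between punctures gives a half twist, and so a conjugate $p_\alpha$ of $p_1$. Call $\alpha$ *monotone* if it runs from left to right, passing above or below each intermediate puncture. If it runs from $i$ to $j+1$, then
$$p_\alpha=\mathrm{Ad}(\sigma_j^{\pm1}\cdots\sigma_{i+1}^{\pm1})\,p_i .$$
Let $s$ be the number of plus signs. In $\mathcal B$ this element is a combination of the $v_k\varphi_l$ with $i\le k,l\le j$. The coefficients of $v_i\varphi_j$ and $v_j\varphi_i$ are $aq^s$ and $a'q^{-s}$, where $a,a'\ne0$ depend only on $i,j$. Hence monotone arcs span $\mathcal B$.

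For $n\le4$, the algebra $H_n/I_n$ is semisimple with simple modules $\Lambda^bV_n$, so $\mathcal P\cong\mathcal B$. In particular monotone arcs span $\mathcal P$. For arcs from $1$ to $4$, the class of $p_\alpha$ modulo shorter monotone arcs depends only on $s$, and these classes $w_s$ satisfy $w_0+w_2=(q+q^{-1})w_1$.

For general $n$, the half twists of two or three monotone arcs placed end to end generate a conjugate of $B_3$ or $B_4$. This has two consequences.

First, monotone arcs span $\mathcal P$. Indeed, either $\sigma_k$ fixes a monotone arc $\alpha$, or cutting $\alpha$ at $k$ and $k+1$ places $\sigma_k$ and $p_\alpha$ in one such conjugate of $H_3$ or $H_4$.

Second, cut a monotone arc at any two intermediate punctures. We find that, modulo shorter arcs, $p_\alpha$ depends only on its endpoints and on $s$, and satisfies a recurrence of order two in $s$. So
$$\dim\mathcal P\le(n-1)+2\tbinom{n-1}2=(n-1)^2,$$
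and $\mathcal P\cong\mathcal B$. Write $\hat x\in\mathcal P$ for the lift of $x\in\mathcal B$.

The isomorphism commutes with conjugation by the tori $\{1+(t-1)p_\alpha\}$. Their Lie algebras span $\mathcal B$, so they generate the group of invertible elements of $1+\mathcal B$. That group is transitive on the rank-one idempotents of $\mathcal B$. Their lifts are therefore idempotent, and by continuity
$$\hat x^2=\mathrm{tr}(x)\,\hat x\quad\text{for all }x\text{ of rank one.}$$

A hook $D$ is a simple $\mathcal P$-module. The kernel of $\mathcal B\to\mathrm{End}(V_n)$ is a sum of two ideals consisting of traceless elements of rank at most one. By Engel's theorem it kills $D$. So $D$ is a simple $\mathfrak{gl}(V_n)$-module on which diagonal matrix units act as idempotents and the other matrix units act with square zero. Its highest weight is thus a non-increasing sequence of ones and zeros, and $D\cong\Lambda^bV_n$.

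Conversely, $\Lambda^bV_n$ is simple, and restricts to $H_4$ as a sum of exterior powers of $V_4$. ∎

## 4. Subspaces normalised by the braid group

**Proposition 2.** *Let $n\ge5$. Let $\mathfrak n$ be a $\mathbb Q$-space of skew elements of $A_n$ that is stable under conjugation by $B_n$. Let $J$ be the ideal of $A_n$ generated by $[\mathfrak n,I_n]$. Then $\tau([A_n,J])\subset\mathfrak n$.*

*Proof.* **Step 1: reduction to $\mathbb C$.** The algebra $A_n\otimes_{\mathbb Q}\mathbb C$ is a product of complex Hecke algebras, one for each pair $\{\zeta,\zeta^{-1}\}$ of primitive $e$-th roots of unity. On that factor $\mathrm{Ad}\,\sigma_i$ has eigenvalues $1$ and $-\zeta^{\pm1}$. The numbers $-\zeta^{\pm1}$ are all distinct and differ from $1$. So the operator equal to $\mathrm{ad}\,p_i$ on one factor and to $0$ on the others is a polynomial in $\mathrm{Ad}\,\sigma_i$.

Fix a factor $H$, and let $I$ be its ideal generated by $f$. Let $\mathcal L\subset H$ be the Lie algebra generated by the $\tau(p_i)=2p_i-1$, and let $\mathfrak m$ be the projection of $\mathfrak n\otimes\mathbb C$ to $H$. Then $[\mathcal L,\mathfrak m]\subset\mathfrak n\otimes\mathbb C$. It suffices to find an ideal $J'$ of $H$ with
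$$[\mathfrak m,I]\subset J',\qquad\tau([H,J'])\subset[\mathcal L,\mathfrak m].$$
Note that a subspace of $H$ is stable under $\mathrm{ad}\,\mathcal L$ exactly when it is stable under $B_n$.

**Step 2: a copy of $\mathfrak{sl}_5$.** Choose matrix units $u_{ab}$, $1\le a,b\le5$, in the $(3,2)$-block of $H_5$, and put $u_{-b,-a}=u_{ab}^*$. Let $\mathfrak s\cong\mathfrak{sl}_5$ be the image under $\tau$ of the traceless matrices of that block. We claim that $\mathfrak s\subset\mathcal L$.

The image of $B_5$ in $PGL(S^{(3,2)})$ is Zariski dense ([FLW]; [Ku, Theorem 1.1]). So the Lie algebra $\mathcal L_5$ generated by $\tau(p_1),\dots,\tau(p_4)$ acts on $S^{(3,2)}$ as $\mathfrak{sl}_5$ or $\mathfrak{gl}_5$. Its image in $H_5/I_5$ has dimension at most $17<24$, by Lemma 1. Hence its ideal $\mathcal L_5\cap I_5$ also acts as $\mathfrak{sl}_5$ or $\mathfrak{gl}_5$, and has derived algebra $\mathfrak s$.

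**Step 3: good elements.** Put $u_{00}=1-\sum_{a\ne0}u_{aa}$ and $H_{ab}=u_{aa}Hu_{bb}$ for $-5\le a,b\le5$. Then $H_{ab}^*=H_{-b,-a}$.

Under the diagonal subalgebra of $\mathfrak s$, the space $H_{ab}$ has weight $\epsilon_a-\epsilon_b$, where $\epsilon_{-a}=-\epsilon_a$ and $\epsilon_0=0$. The only relation among $\epsilon_1,\dots,\epsilon_5$ involves all five, so a nonzero weight determines the pair $\{(a,b),(-b,-a)\}$.

We have $[\tau x,\tau y]=\tau[x,y]-\tau[x,y^*]$. For $x\in H_{ab}$ and $y\in H_{bc}$ this gives
$$[\tau x,\tau y]=\tau(xy)\quad\text{if }|a|,|b|,|c|\text{ are distinct},\tag{1}$$
$$[\tau x,\tau y]=\tau[x,y]\quad\text{if }c=a\text{ and }|a|\ne|b|.\tag{2}$$

Let $x\in H_{ab}$ with $(a,b)\ne(0,0)$. Choose $a',b'$ with the same signs as $a,b$ (zero staying zero) and with $|a'|\ne|b'|$. Call $x$ *$\mathfrak m$-good* if $\tau(u_{a'a}xu_{bb'})\in\mathfrak m$. By (1) and Step 2, this does not depend on the choice. Define *$\mathcal L$-good* in the same way. Goodness is preserved by $*$, and (1) gives:

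> **Product rule.** Let $x\in H_{ab}$ and $y\in H_{bc}$, where at most one of $a,b,c$ is $0$. If one factor is $\mathfrak m$-good and the other is $\mathcal L$-good, then $xy$ is $\mathfrak m$-good.

A vector $Y\in\mathfrak m$ of nonzero weight is a sum of $\mathfrak m$-good elements. This is immediate unless $Y\in H_{a,-a}$. In that case $[\tau u_{ba},Y]=\tau(u_{ba}Y)$ for $b\ne a$ of the same sign, so $Y$ is good. All these statements also hold with $\mathcal L$ in place of $\mathfrak m$.

**Step 4: every element of $H_{ab}$, $(a,b)\ne(0,0)$, is $\mathcal L$-good.** The nonzero weight spaces of $\mathcal L$ generate a Lie subalgebra that is an ideal of $\mathcal L$. So the associative algebra $\mathfrak a$ they generate (without unit) is stable under $\mathrm{ad}\,\mathcal L$ and under $B_n$. It contains $I_5$, and the ideal of $\mathfrak a$ generated by $I_5$ is $\mathfrak a$ itself.

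Let $\mathfrak a^\pm$ be the $\pm1$-eigenspaces of $\mathrm{ad}\,p_1$ in $\mathfrak a$. Then
$$\mathfrak a^++\mathfrak a^-+\mathfrak a^+\mathfrak a^-+\mathfrak a^-\mathfrak a^+$$
is an ideal of $\mathfrak a$, closed under multiplication by $p_1$ on both sides. It meets both simple factors of $I_5$, so it equals $\mathfrak a$. Conjugating by $B_n$, we see that $\mathfrak a$ is an ideal of $H$. It therefore contains every $H_{ab}$ with $(a,b)\ne(0,0)$.

So these spaces are spanned by products of $\mathcal L$-good elements. In such a product, first multiply across each interior index $0$, and then multiply starting from an end with nonzero index. The product rule shows that the result is $\mathcal L$-good.

**Step 5: the ideal.** Let $Y=\sum Y_a\in\mathcal L$ have weight zero, with $Y_a\in H_{aa}$, and let $x\in H_{0b}$ be $\mathfrak m$-good. Then $[Y,\tau x]=\tau(Y_0x-xY_b)$. The element $xY_b$ is $\mathfrak m$-good by Step 4, so $Y_0x$ is too.

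The weight-zero part of $\mathcal L$ generates $H/I$. So the unital algebra $H_{00}$ is generated by such $Y_0$ and by the $H_{0c}H_{c0}$ with $c\ne0$. Hence $H_{00}x$ consists of $\mathfrak m$-good elements. Applying $*$ gives the same for right multiplication.

Let $J'$ be the ideal generated by the $\mathfrak m$-good elements. By the above and the product rule, $J'\cap H_{ab}$ consists of $\mathfrak m$-good elements whenever $(a,b)\ne(0,0)$.

Vectors of nonzero weight in $\mathfrak m$ lie in $J'$. If $Y\in\mathfrak m$ has weight zero and $x\in H_{ab}$ with $|a|\ne|b|$, then $\tau[Y,x]=[Y,\tau x]\in\mathfrak m$, so $[Y,x]\in J'$. Such $x$ generate $I$ as an algebra. Thus $[\mathfrak m,I]\subset J'$.

Next let $y\in J'\cap H_{ab}$ with $a\ne b$. If $|a|\ne|b|$, then $\tau y\in[\mathfrak s,\mathfrak m]$. If $b=-a$, then $\tau y=[\tau u_{ac},\tau(u_{ca}y)]$ for $c\ne a$ of the same sign. In both cases $\tau y\in[\mathcal L,\mathfrak m]$.

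It remains to treat $[x,y]$ with $x\in H_{ab}$ and $y\in J'\cap H_{ba}$. Inserting matrix units, we write $y$ as a sum of products $y'y''\in H_{bc}H_{ca}$ with $|c|\notin\{0,|a|,|b|\}$ and with one factor in $J'$. Then
$$[x,y'y'']=[xy',y'']+[y''x,y'],$$
and (2) shows that $\tau$ maps both terms into $[\mathcal L,\mathfrak m]$. ∎

**Proof of Theorem A(1).** Let $\mathfrak n$ be the Lie algebra of the Zariski closure of $\Gamma_n$. By the density quoted in Step 2, $\mathfrak n\cap A_5$ does not centralise the simple ring $I_5\subset A_5$. So $J=I_n$. If $D$ is not a hook, $I_n$ maps onto $E_D$. The image of $\mathfrak n$ then contains $\tau([E_D,E_D])=\mathrm{Lie}\,G_D$. ∎

## 5. A unipotent twist

Let $T_k=q^{k(k-1)/2}X_1\cdots X_k$ be the full twist on the first $k$ strands. Since $H_{e-1}$ is semisimple, $T_{e-1}^e=1$. So $T_e^e=X_e^e$, and this element is unipotent. It lies in $\Gamma_e$, because its exponent sum is divisible by $2e$. Put
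$$z=\log T_e^e\in A_e .$$
Thus $z$ kills a module exactly when $X_e$ is semisimple on it.

The element $z$ is central and nilpotent in $H_e$. Partitions of $e$ that are not hook-shaped are cores, so $f$ lies in a product of simple blocks of $H_e$. Hence $fz=0$.

**Lemma 3.** *(i) For $n>e$, the element $z$ does not kill any hook of dimension greater than $1$.*

*(ii) For $n\ge e$, it kills $D^\lambda$ if and only if $\chi(\lambda)\le e$.*

*Proof.* (i) By Lemma 1, the restriction to $H_{e+1}$ has a factor $S^{(a+1,1^b)}$ with $a,b\ge1$ and $a+b=e$. This factor has a weight ending in $(a,a)$. Apply (R2).

(ii) One direction is (R5). Suppose that $\chi(\lambda)>e$. By induction we may assume that every composition factor $D^\mu$ of the restriction has $\chi(\mu)\le e$. By (i) it suffices to show that $\lambda$ is a hook-shaped partition of $e+1$.

Let $\lambda$ have $k$ rows, and let $A$ be a good node. Removing $A$ lowers $\chi$. So either $A=(k,1)$, or $A=(1,\lambda_1)$ and $\chi(\lambda)=e+1$. In the second case $(k,\lambda_k)$ has the same residue as $A$ and has no addable node of that residue above it. It is then a lower normal node, which is impossible.

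So $\lambda_k=1$, and every normal node has residue $1-k$. Since $\lambda\setminus A$ is $e$-regular with $\chi\le e$, we have $k\le e$.

The highest removable node $B$ is normal and differs from $A$. If $\lambda\setminus B$ is not $e$-regular, then $\lambda=(2,1^{e-1})$ and we are done. Otherwise $\chi(\lambda\setminus B)\le e$, which forces $\lambda_1+k-1=e+1$.

Suppose that $\lambda$ is not hook-shaped. Then it has a removable node $(r,c)$ with $r,c\ge2$, and $3-k\le c-r\le\lambda_1-2$. The diagonal of any addable node above it is at distance at most $\lambda_1+k-3=e-1$, so this node is normal. But $2\le(c-r)-(1-k)\le e-1$, so its residue is not $1-k$. This is a contradiction. ∎

Call a simple module *large* if neither $f$ nor $z$ kills it. By Lemma 3(ii), large modules exist only for $n\ge e+2$. A simple module that is not Jones–Wenzl is either large, or a hook of dimension greater than $1$ with $n>e$.

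**Lemma 4.** *If $D$ is a large $H_n$-module, then $[z,I_{n-1}]D\ne0$.*

*Proof.* Suppose not, and put $m=n-1>e$. For $h,h'\in H_m$ we have $z(hf)h'=hfzh'=0$ on $D$. So $z$ kills $I_mD$.

Let $D[i]\ne0$ have socle $S$. By (R6), $\dim S>1$. If $I_mD[i]\ne0$, then this submodule contains $S$. Hence $zS=0$, and $S$ is not a hook by Lemma 3(i). The head of $D[i]$ is also $S$, so $I_mD[i]=D[i]$ and $zD[i]=0$.

Thus $D=C\oplus C'$, where each part is a sum of spaces $D[i]$. The part $C$ is killed by $z$ and has no hook in its socle, and $C'$ is killed by $f$. Both are nonzero because $D$ is large.

Suppose that $n\ge e+3$. Since $D$ is simple, $\sigma_{n-1}$ induces a nonzero $H_{n-2}$-homomorphism $C'\to C$. Its image is killed by both $f$ and $z$, so it has a one-dimensional submodule by Lemma 3(i). By (R6), $C$ has a hook in its socle. This is a contradiction.

Suppose that $n=e+2$. If $0\ne D[i]\subset C'$, its socle is $S=S^{(a+1,1^b)}$ with $a,b\ge1$ and $a+b=e$. The residue $i$ is that of an addable node, so $i\in\{a+1,a-1,0\}$. The simple hooks $S^{(a+2,1^b)}$ and $S^{(a+1,1^{b+1})}$ have $S$ as their component of residue $a+1$ and $a-1$ respectively. By (R3) it follows that $i=0$ and $a\ne\pm1$ in $\mathbb Z/e$.

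So $C'=D[0]$, and $D$ has a weight ending in $(a,a,0)$. By (R2), $z$ is nonzero on a weight space ending in $(a,0,a)$. That space lies in $D[a]\subset C$, again a contradiction. ∎

## 6. Three arithmeticity lemmas

Let $\mathcal V$ be a space with a form over $\Delta$ as in §2, and let $G$ be its special unitary group. Let $W\ne0$ be a totally isotropic subspace with $W^\perp\neq W$. The elements of $G$ acting trivially on $W$ and on $W^\perp/W$ form the unipotent radical $U_W$ of a parabolic subgroup. The *linear part* $g\mapsto(g-1)|_{W^\perp}$ identifies the abelianisation of $U_W$ with $\mathrm{Hom}_\Delta(W^\perp/W,W)$.

The real rank of $G$ is at least $[F:\mathbb Q]\ge2$. So by (A1), when $G$ is almost $\mathbb Q$-simple, a Zariski-dense $\Gamma\subset G(\mathbb Z)$ is arithmetic as soon as the linear parts of $\Gamma\cap U_W$ span over $\mathbb Q$.

**Lemma 5.** *Let $\Gamma\subset G(\mathbb Z)$ be Zariski dense. Let $0\ne W\subset Z$ be totally isotropic subspaces with $\dim Z\ge5\dim W$. Let $\mathfrak y$ be a $\mathbb Q$-space of skew endomorphisms with image in $Z$, all virtually in $\Gamma$. Assume that*

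*(a) $Y(W^\perp)=W$ for some $Y\in\mathfrak y$;*

*(b) every subspace of $\mathcal V$ of dimension $\dim W$ is killed by a nonzero element of $\mathfrak y$.*

*Then $\Gamma$ is arithmetic.*

*Proof.* Put $\mathcal V'=W^\perp/W$. Its dimension is at least $8$. So $\mathfrak{su}(\mathcal V')$ is simple over $\mathbb Q$ and generates $\mathrm{End}_\Delta(\mathcal V')$ as a $\mathbb Q$-algebra.

For $g\in G$ put $\mathfrak y_g=\{Y\in g\mathfrak yg^{-1}:YW=0\}$. Let $\Omega\subset G$ be the open set where $\dim\mathfrak y_g$ is minimal and $gZ\cap W=0$. It is nonempty by Witt's theorem, and it is stable under left multiplication by the stabiliser of $W$. Let $\mathfrak c\subset\mathfrak{su}(\mathcal V')$ be spanned over $\mathbb Q$ by the actions of the $\mathfrak y_g$ with $g\in\Gamma\cap\Omega$.

The $\mathfrak y_g$ form a vector bundle on $\Omega$. So the condition that $\mathfrak y_g$ acts through $\mathfrak c$ is closed, and by density it holds on all of $\Omega$. Hence $\mathfrak c$ is stable under $SU(\mathcal V')$, and is an ideal.

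This ideal is nonzero. Indeed, for $g\in\Gamma\cap\Omega$, condition (b) gives $0\ne Y\in\mathfrak y_g$. If $Y$ acted as zero on $\mathcal V'$, then $YW^\perp\subset W\cap gZ=0$. This would give $\mathrm{im}\,Y=(\ker Y)^\perp\subset W\cap gZ=0$. Thus $\mathfrak c=\mathfrak{su}(\mathcal V')$.

Let $M\subset\mathrm{Hom}_\Delta(\mathcal V',W)$ be the $\mathbb Q$-span of the linear parts of $\Gamma\cap U_W$. For $g\in\Gamma$ and $Y\in\mathfrak y_g$, some $1+NY$ lies in $\Gamma$, and it fixes $W$ pointwise. Conjugating by these elements shows that $M\circ\mathfrak c\subset M$. So $M$ is a right $\mathrm{End}_\Delta(\mathcal V')$-module. By (a) it contains a surjection, so it is all of $\mathrm{Hom}_\Delta(\mathcal V',W)$. ∎

The next lemma is known [V, MN]. We include a short proof.

**Lemma 6.** *For $n>e$, the image $\Gamma$ of $\Gamma_n$ in $SU(V_n)$ is arithmetic.*

*Proof.* By Lemma 1 and Step 1 of Proposition 2, the Lie algebra of the closure of $\Gamma$ is an ideal of $\mathfrak{su}(V_n)$. It contains the nonzero image of $z$. So $\Gamma$ is Zariski dense.

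Divide the $\sigma_i$ by $q$, so that they act as unitary reflections in the $v_i$. The span $R$ of $v_1,\dots,v_{e-1}$ has a one-dimensional radical $Kw$, complementary to the span $R_0$ of $v_1,\dots,v_{e-2}$. Put $U=U_{Kw}$. We identify the linear part of $g\in U$ with $gx-x\in w^\perp/Kw$, where $\langle w,x\rangle=1$. Let $M$ be the $\mathbb Q$-span of the linear parts of $\Gamma\cap U$.

The group $B_e$ fixes $R^\perp$ pointwise, and $w^\perp=R+R^\perp$. The twist $T_{e-1}$ acts on $R_0$ by the scalar $q$, and $\sigma_{e-1}$ does not preserve $R_0$. So their commutator lies in $U$ and has a nonzero linear part in $R/Kw$.

For $i<e$, the space $M$ is stable under $\sigma_i$, hence under $Kp_i$. So it contains the simple module $R/Kw$. Taking commutators, we find that $\Gamma$ contains a lattice in the centre of $U$.

Let $x=gw/\langle w,gw\rangle$ with $g\in\Gamma$ and $\langle w,gw\rangle\ne0$. Then $\Gamma$ contains lattices in two opposite unipotent subgroups of $SU(Kw+Kx)\cong SL_{2}/F$. By (A1) it contains an arithmetic subgroup of this group. Fix a unit $\eta$ of $F$ of infinite order. Let $d_x$ multiply $w$ by $\eta$, multiply $x$ by $\eta^{-1}$, and fix their orthogonal complement. A power of $d_x$ lies in $\Gamma$.

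For two such vectors $x,x'$ and suitable $N\ge1$, the element $d_x^Nd_{x'}^{-N}\in\Gamma\cap U$ has linear part $(\eta^N-1)(x'-x)$. Conjugation by $d_x^N$ shows that $M$ is a vector space over $\mathbb Q(\eta^N)$. So $x'-x\in M$. By Zariski density these differences span $w^\perp/Kw$ over $\mathbb Q$. ∎

**Lemma 7.** *Let $N$ be a connected $\mathbb Q$-group generated by unipotent subgroups, and let $\Lambda\subset N(\mathbb Z)$ be Zariski dense. Suppose that each $\mathbb Q$-simple adjoint quotient $N_1,\dots,N_t$ of $N$ has real rank at least $2$, and that $\Lambda$ has arithmetic image in each. Then $\Lambda$ is arithmetic in $N$.*

*Proof.* We first record a consequence of (A2). Let $N'$ be a quotient of $N$ that maps onto a product $L$ of some of the $N_j$. Suppose the image of $\Lambda$ in $N'$ injects into $L$, with arithmetic image. Applying (A2) to each factor, the inverse map virtually extends to a morphism from a finite cover of $L$ to $N'$. This morphism is onto by density. So $N'\to L$ has finite kernel.

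Suppose that $\Lambda$ has arithmetic image in $N_1\times\dots\times N_{j-1}$. By the previous paragraph, its image in $N_1\times\dots\times N_j$ meets $N_j$ nontrivially. By (A2) the intersection is arithmetic in $N_j$. Inductively, $\Lambda$ has arithmetic image in $L=\prod_jN_j$.

Let $R$ be the Zariski closure of $\Lambda\cap\ker(N\to L)$. Applying the first paragraph to $N/R$, we see that $R$ contains the unipotent radical of $N$. So $\Lambda$ meets that radical in an arithmetic subgroup, and the lemma follows. ∎

## 7. Proof of Theorem A(2)

We prove the following statement by induction on $n$. It is vacuous for $n\le e+1$.

> $(\mathrm P_n)$ For every large $H_n$-module $D$, the image of $\Gamma_n$ in $G_D$ is arithmetic, and $\mathcal V_D$ has Witt index at least $5$.

For $m>e$, let $\Lambda_m\subset\Gamma_m$ be generated by the $B_m$-conjugates of $T_e^e$. Let $N_m$ be its Zariski closure in the unit group of the whole algebra $A_m$.

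**Step 1: $(\mathrm P_m)$ implies that $\Lambda_m$ is arithmetic in $N_m$.** The group $N_m$ is generated by unipotent one-parameter subgroups. It acts trivially on Jones–Wenzl modules, and it acts on hooks through $V_m$. So the map $N_m\to\prod G_S$, where $S$ runs over $V_m$ and the large modules, has unipotent kernel.

By $(\mathrm P_m)$, Lemma 6 and (A2), the image of $\Lambda_m$ in each $G_S$ is arithmetic. Each $G_S$ is isotropic, so it has real rank at least $2$. Every $\mathbb Q$-simple adjoint quotient of $N_m$ is the adjoint group of some $G_S$. Lemma 7 now applies.

Now let $D$ be a large $H_n$-module, put $m=n-1\ge6$, and assume $(\mathrm P_m)$. A bar denotes the image in $E_D$. Let $\mathfrak n=\mathrm{Lie}\,N_m$, and let $J\subset A_m$ be the ideal generated by $[\mathfrak n,I_m]$. Since $z\in\mathfrak n$, Lemma 4 gives $\bar J\ne0$. Proposition 2 and Step 1 give:
$$\text{every nilpotent element of }\tau([\bar A_m,\bar J])\text{ is virtually in }\bar\Gamma_n.\tag{3}$$

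**Step 2: a central element.** The elements of $\bar J$ killed on both sides by the radical of $A_m$ form a nonzero $*$-stable bimodule. After extension of scalars to $K$, they preserve each $D'[i]$ with $D'\in\{D,D^\#\}$, and act on it by maps from its head to its socle.

By (R3), the extended bimodule is thus a sum of bimodules $\mathrm{End}_K(S)$ with $S$ simple. So the original bimodule contains a nonzero element $c$ that commutes with $A_m$. Replace $c$ by a nonzero one of $c\pm c^*$, and multiply by a suitable central idempotent of $A_m/\mathrm{rad}\,A_m$. We obtain
$$0\ne c\in\bar J,\qquad c\text{ central in }\bar A_m,\qquad c^*=\pm c,\qquad\bar A_mc=E_Sc,$$
where $S$ is a simple $H_m$-module and $x\mapsto xc$ is injective on $E_S$.

For $D'\in\{D,D^\#\}$, the space $cD'$ lies in the socle of $D'|_{H_m}$. It is therefore a multiplicity-free sum of modules from $\{S,S^\#\}$. By (R6), $\dim S>1$.

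**Step 3: a five-dimensional subspace $L\subset\mathcal V_S$.** If $c^2\ne0$, then $c$ has nonzero image in $E_S$, so $JS\ne0$. Hence $S$ is large, and by $(\mathrm P_m)$ we can take $L$ totally isotropic.

If $c^2=0$, take any five-dimensional $L$. For this to exist it suffices that $\dim S\ge5$, and that $\dim S\ge10$ when $S\cong S^\#$. If $S$ is not a hook, both bounds follow by restriction to $H_5$. If $S=\Lambda^bV_m$, then $\dim S\ge\dim V_m\ge5$. If moreover $S\cong S^\#$, then $p_1$ has rank $\frac12\dim S$, so $\dim V_m=2b\ge6$ and $\dim S\ge20$.

**Step 4: a multiplicity bound.** Write the $E_S$-module $c\mathcal V_D$ as $\mathcal V_S\otimes_{\Delta_S}P$, where $P$ is a $(\Delta_S,\Delta_D)$-bimodule. Put $k=\dim_{\Delta_D}P$ and $k'=\dim_{\Delta_S}P$. Then
$$kk'=\frac{\dim_FcE_Dc}{\dim_FE_S}=\frac{\sum_{D'\in\{D,D^\#\}}(\dim cD')^2}{\sum_{S'\in\{S,S^\#\}}(\dim S')^2}.$$
We claim that $kk'\le2$. By Step 2 this can fail only if $D\not\cong D^\#$, $S\not\cong S^\#$, and $S,S^\#$ are the socles of $D'[i],D'[j]$ for some $D'$ and some $i\ne j$.

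In that case let $\beta$ be the content of $S$. The content of $D'$ is $\beta+\{i\}=(-\beta)+\{j\}$, where $-\beta$ is the multiset of negated entries. Adding this equation to its negated form gives $\{i,-i\}=\{j,-j\}$, so $j=-i$. Then $D'[i]$ and $D'^\#[i]$ both have socle $S$. By (R3), $D'\cong D'^\#$, a contradiction.

**Step 5: applying Lemma 5.** For $x,y\in\mathcal V_S$, let $r_{x,y}\in E_S$ be the map $w\mapsto x\langle y,w\rangle$. Put $Z=L\otimes P$. It is the sum of the images of the $r_{x,y}c$ with $x\in L$.

For $x,x'\in L$, the product $(r_{x,y}c)^*(r_{x',y'}c)$ vanishes, because $\langle x,x'\rangle=0$ or $c^2=0$. So $Z$ is totally isotropic of dimension $5k$. This proves the assertion about the Witt index.

For independent orthogonal $x,y\in L$, put
$$Y(x,y)=\tau(r_{x,y}c)=(r_{x,y}\pm r_{y,x})c\ne0 .$$
If $\pi\in E_S$ is a projection onto the line of $x$, then $r_{x,y}=[\pi,r_{x,y}]$. So $Y(x,y)\in\tau([\bar A_m,\bar J])$. The $\mathbb Q$-span $\mathfrak y$ of these elements consists of skew maps with image in $Z$. They have square zero, so by (3) they are virtually in $\bar\Gamma_n$.

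Fix one such pair $x,y$, and put $W=x\otimes P$, the image of $r_{x,y}c$. It has dimension $k$, and $W^\perp=\ker(r_{y,x}c)$. Hence
$$Y(x,y)W^\perp=r_{x,y}(x^\perp\otimes P)=W .$$
This is condition (a).

Let $W'\subset\mathcal V_D$ have dimension $k$. Then $cW'\subset L'\otimes P$ for some $L'\subset\mathcal V_S$ of dimension at most $kk'\le2$. The space $L\cap L'^\perp$ has dimension at least $3$, so it contains independent orthogonal vectors $x',y'$. The element $Y(x',y')$ kills $W'$. This is condition (b).

By Theorem A(1) and Lemma 5, $\bar\Gamma_n$ is arithmetic. This proves $(\mathrm P_n)$.

Together with Lemma 6, this proves Theorem A(2) for simple modules. For a direct sum, the identity component of the closure of $\Gamma_n$ is, up to isogeny, a subdirect product of groups $G_S$ as in Step 1. The image of $N_n$ is a normal subgroup that maps onto every $G_S$, so it is the whole identity component. Step 1 completes the proof. ∎

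## 8. Finite fields

Let $p$, $q$ and $k$ be as in Theorem B. Let $\mathfrak B$ be the Artin group of type $A_{n-1}$, $D_n$ or $\widetilde A_{n-1}$ with $n\ge6$, or of type $E_7$ or $E_8$. Each of these diagrams contains a path $\Pi$ with four vertices such that every other vertex lies on an induced path beginning with $\Pi$, read in one of its two directions.

As in §2, define the Hecke algebra $A$ over $k$, its involution $*$, and the image $\Gamma$ of $[\mathfrak B,\mathfrak B]$. Use $\Pi$ to regard $f$ and $I_5$ as lying in $A$.

A finite algebra $E$ with involution is *$*$-simple* if it has no proper nonzero $*$-stable ideal. The derived group $U(E)'$ of $\{g\in E:g^*g=1\}$ is then a finite classical group $SL$, $SU$, $Sp$ or $\Omega$.

**Theorem 8.** *Let $E_1,\dots,E_t$ be distinct finite $*$-simple quotients of $A$ in which $f\ne0$. Then the image of $\Gamma$ in $\prod E_j$ is $\prod U(E_j)'$.*

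*Proof.* The only input is the semisimple case on at most seven strands. By [BMM, Theorem 1.1 and §5], for $m=6,7$ the group $\Gamma_m$ is the direct product of

- a special linear or special unitary group of degree $m-1$, acting on the hook blocks, and
- the groups $U(E)'$, where $E$ runs over the $*$-simple factors of $I_m$.

For each generator $\sigma$ outside $\Pi$ there is a homomorphism $B_m\to\mathfrak B$, with $m=6$ or $7$, sending $\sigma_1,\dots,\sigma_4$ to $\Pi$ and $\sigma_{m-1}$ to $\sigma$. This holds because, for $j\ge6$, the generators $\sigma_6$ and $\sigma_j$ are conjugate in $\langle\sigma_6,\dots,\sigma_j\rangle$.

Call the resulting images of the $\Gamma_m$ *local groups*, and call their additive spans *local algebras*. The local groups are perfect and their conjugates generate $\Gamma$. So $\Gamma$ is perfect, and it maps into $\prod U(E_j)'$.

The algebra $I_5$ is $M_5(k)\times M_5(k)^{\mathrm{op}}$ or $M_5(k(q))$. Choose a primitive idempotent $\varepsilon\in I_5$ with $\varepsilon\varepsilon^*=\varepsilon^*\varepsilon=0$, and put $\varepsilon_0=1-\varepsilon-\varepsilon^*$. Then $I_5\varepsilon_0I_5=I_5$. Consider the group
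$$U=\{1+v-v^*+w:\ v\in\varepsilon_0A\varepsilon,\ w\in\varepsilon^*A\varepsilon,\ w+w^*=-v^*v\}.$$
We claim that $U\subset\Gamma$. Let $M\subset\varepsilon_0A\varepsilon$ be the additive group of those $v$ that occur in $\Gamma\cap U$. By [BMM], $M$ contains $\varepsilon_0I_5\varepsilon$.

If $g\in\Gamma$ satisfies $g\varepsilon=\varepsilon$ and $g\varepsilon^*=\varepsilon^*$, then conjugation by $g$ replaces $v$ by $gv$. In $\Gamma_m$, such elements include the hook factor and each group $U(\varepsilon_0E\varepsilon_0)'$. The latter is a perfect classical group of degree at least $3$, and of degree at least $12$ in the bilinear case. It spans $\varepsilon_0E\varepsilon_0$ additively. Since the product is direct, $M$ is stable under left multiplication by $\varepsilon_0R\varepsilon_0$ for every local algebra $R$.

Let $A'$ be the ring generated by the local algebras. Each of them contains $I_5$, and $1\in\varepsilon_0+I_5\varepsilon_0I_5$. Inserting this expression for $1$ after each factor of a product gives $M\supset\varepsilon_0A'\varepsilon$.

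Let $s_1$ be a generator in $\Pi$. It normalises $A'$, and every generator lies in $A's_1$. So $A=A'k[s_1]$. Since $k[s_1]\varepsilon\subset I_5\subset A'$, we get $A\varepsilon=A'\varepsilon$. Thus $M=\varepsilon_0A\varepsilon$.

Commutators in $\Gamma\cap U$ now give all elements $1+\tau(v^*v')$ with $v,v'\in\varepsilon_0A\varepsilon$. The products $v^*v'$ span $\varepsilon^*A\varepsilon$, and $p$ is odd. So $\Gamma$ contains $1+w$ for every skew $w\in\varepsilon^*A\varepsilon$. This proves the claim.

Exchanging $\varepsilon$ and $\varepsilon^*$ gives a second subgroup $U^-\subset\Gamma$. The map $A\to\prod E_j$ is onto. So $U$ and $U^-$ map onto products of unipotent radicals of opposite proper parabolic subgroups of the $U(E_j)'$. These generate $\prod U(E_j)'$. ∎

**Proof of Theorem B.** Apply Theorem 8 to the image of $A$ in $\mathrm{End}(D)\times\mathrm{End}(D^\#)$. By Lemma 1, $f$ is nonzero there. As in §2, this image is $M_d(k)\times M_d(k)^{\mathrm{op}}$, or $M_d(k(q))$ with a unitary involution, or $M_d(k)$, in the three cases of the theorem. ∎

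The Artin group of type $B_n$ contains the Artin group of type $\widetilde A_{n-1}$ as a normal subgroup generated by conjugates of $\sigma_1$, and the two have the same commutator subgroup [KP]. Theorem 8 therefore also applies to Hecke algebras of type $B_n$ and to Ariki–Koike algebras, with no condition on their other nonzero parameters.
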